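\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\D{\Delta}
\def\e{\epsilon}
\def\one{\mathbf{1}}
\def\sci{\chi'_s}
\def\fsci{\chi'_{s,f}}

\title{Strong chromatic index via one-sided random choices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two bounds on the strong chromatic index. The first says that a bipartite graph whose sides have maximum degrees $\D_A$ and $\D_B$ has a strong edge-coloring with $(1+o(1))\D_A\D_B$ colors as $\D_A\D_B\to\infty$. This is asymptotically sharp, and it settles the asymptotic forms of conjectures of Faudree, Gy\'arf\'as, Schelp, and Tuza (1989) and of Brualdi and Quinn Massey (1993). The second says that $(4/3+o(1))\D^2$ colors suffice for every graph of maximum degree $\D$. This falls short of the constant $5/4$ conjectured by Erd\H{o}s and Ne\v{s}et\v{r}il, but improves on the earlier constant $1.73$. For the fractional strong chromatic index, both bounds hold with no error term.
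\end{abstract}

\section{Introduction}

We study two long-standing problems on partitioning the edges of a graph into few induced matchings. One concerns bipartite graphs, and the other concerns all graphs of a given maximum degree.

Two distinct edges of a graph $G$ \emph{conflict} if they share an endpoint or are joined by an edge of $G$. An edge-coloring is \emph{strong} if conflicting edges get different colors, that is, if every color class is an induced matching. The least number of colors in such a coloring is the \emph{strong chromatic index} $\sci(G)$. If $G$ has maximum degree $\D$, then each edge conflicts with fewer than $2\D^2$ others, so $\sci(G)\le 2\D^2$.

Faudree, Gy\'arf\'as, Schelp, and Tuza \cite{FGST} conjectured that $\sci(G)\le\D^2$ when $G$ is bipartite. Brualdi and Quinn Massey \cite{BQ} made the stronger conjecture that $\sci(G)\le \D_A\D_B$ when the two sides of $G$ have maximum degrees $\D_A$ and $\D_B$. We confirm both conjectures asymptotically.

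\begin{theorem}\label{th1}
For every $\e>0$ there is $D_0=D_0(\e)$ with the following property. Let $G$ be a bipartite graph with sides $A$ and $B$, in which the degrees in $A$ are at most $\D_A$ and the degrees in $B$ are at most $\D_B$. If $\D_A\D_B\ge D_0$, then
$$\sci(G)\le(1+\e)\D_A\D_B.$$
\end{theorem}

Any two edges of a complete bipartite graph conflict, so the leading constant $1$ is optimal. No assumption is made on the ratio $\D_A/\D_B$. The conjecture of Brualdi and Quinn Massey is known when one side has maximum degree two \cite{N} or three \cite{HYZ}. For unrestricted degrees, Hao, Yang, and Yu recently obtained the following.

\begin{theorem}[\cite{HYY}]
If $G$ is as in Theorem~\ref{th1} and $\D_A\D_B$ is sufficiently large, then $\sci(G)\le1.676\,\D_A\D_B$.
\end{theorem}

Davey, Hurley, de Joannis de Verclos, Kang, and Volec \cite{DHJKV} used flag algebras to get a bound of about $1.63\D^2$ for bipartite graphs of large maximum degree $\D$. Further recent estimates, including some for graphs with a forbidden bipartite subgraph, appear in \cite{Comp}. We know of no earlier bound with leading constant $1$ that covers all bipartite graphs.

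For graphs that need not be bipartite, Erd\H{o}s and Ne\v{s}et\v{r}il (see \cite{E}) conjectured in 1985 that $\sci(G)\le\frac54\D^2$. For even $\D$, this value is attained by a blow-up of the five-cycle. Molloy and Reed \cite{MR} lowered the trivial constant $2$ to $1.998$ for large $\D$. It was then reduced to $1.93$ by Bruhn and Joos \cite{BJ}, to $1.835$ by Bonamy, Perrett, and Postle \cite{BPP}, and to $1.772$ by Hurley, de Joannis de Verclos, and Kang \cite{HJK}. The best bound that we know of is the following.

\begin{theorem}[\cite{DHJKV}]
If $G$ has sufficiently large maximum degree $\D$, then $\sci(G)\le1.73\,\D^2$.
\end{theorem}

Our second theorem closes more than four fifths of the gap between this bound and the conjecture.

\begin{theorem}\label{th2}
For every $\e>0$ there is $\D_0=\D_0(\e)$ such that, for all $\D\ge\D_0$, every graph $G$ with maximum degree at most $\D$ satisfies
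$$\sci(G)\le\left(\frac43+\e\right)\D^2.$$
\end{theorem}

The \emph{fractional strong chromatic index} $\fsci(G)$ is the least total weight of a nonnegative weighting of the induced matchings of $G$ that covers every edge with weight at least $1$. For this parameter, our theorems give exact statements in every degree.

\begin{corollary}\label{frac}
Every bipartite graph $G$ with side maximum degrees $\D_A$ and $\D_B$ satisfies $\fsci(G)\le\D_A\D_B$. Every graph $G$ with maximum degree $\D$ satisfies $\fsci(G)\le\frac43\D^2$.
\end{corollary}

The first statement settles the fractional forms of both bipartite conjectures. It improves a bound of about $1.48\D^2$ due to D\k{e}bski \cite{D}.

The line of work that starts with \cite{MR} shows that neighborhoods in the conflict graph are sparse and then applies a general coloring theorem. We start instead from one-sided random choices, as in the scheme that Chakraborti \cite{C} used for balanced colorings of bipartite graphs. In that scheme, one side makes unconstrained random choices, and the other side then picks uniformly among the options left to it. A coupon collector estimate and the local lemma control the outcome. In our argument, the first side draws random \emph{orders} in place of colors. In each order of $A$, every vertex of $B$ collects its first neighbor, and the edges collected in one order can be colored greedily with $\D_A$ colors. After many orders, every edge has been collected many times, and it picks uniformly among the orders available to it. For Theorem~\ref{th2}, a random greedy independent set takes the place of the side $A$.

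Some other ingredients also have precedents. Selecting the first element of a neighborhood in a random order is familiar from the proof of the Caro--Wei bound, and random splitting into parts with disjoint palettes is a standard use of the local lemma (see \cite{AS} for both). Classes with at most one edge at each vertex of $B$ are used in \cite{HYZ} for $\D_B=3$. The constant $4/3$ appears in the bound of Faron and Postle \cite{FP} for sets of pairwise conflicting edges. Like them, we track the degree sum of an edge after neighborhoods are deleted.

\medskip
\noindent\textbf{Organization.} Section~2 collects our tools and derives Corollary~\ref{frac} from the two theorems. In Section~3, we prove a rounding lemma and use it to obtain Theorem~\ref{th1}. Section~4 reduces Theorem~\ref{th2} to three claims, which are verified in Section~5. Section~6 discusses what remains open.

All graphs are finite and simple, and logarithms are natural. We write $N(v)$ for the neighborhood of $v$ and $N[v]=N(v)\cup\{v\}$. The distance from a vertex to an edge is its distance to the nearer endpoint.

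\section{Preliminaries}

Our colorings are assembled from sets of edges that can be colored greedily.

\begin{definition}
Let $k$ be a positive integer. A set $S\subseteq E(G)$ is \textbf{\boldmath$k$-thin} if it has a linear order in which every edge conflicts, in $G$, with fewer than $k$ earlier edges of $S$.
\end{definition}

\begin{observation}\label{greedy}
Every subset of a $k$-thin set is $k$-thin. Every $k$-thin set is a union of at most $k$ induced matchings of $G$.
\end{observation}

Let $G^{(t)}$ be obtained from $G$ by replacing each vertex with $t$ independent copies and each edge with a complete bipartite graph.

\begin{observation}\label{blowup}
For every positive integer $t$, we have $\fsci(G)\le\sci(G^{(t)})/t^2$.
\end{observation}

\begin{proof}
Two distinct edges of $G^{(t)}$ conflict whenever their projections to $G$ are equal or conflict. So each class of a strong edge-coloring of $G^{(t)}$ projects injectively onto an induced matching of $G$, and each edge of $G$ lies in $t^2$ of these projections. Give each projection weight $1/t^2$.
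\end{proof}

Passing to $G^{(t)}$ multiplies all degrees by $t$ and preserves bipartiteness. Corollary~\ref{frac} therefore follows by applying Theorems~\ref{th1} and~\ref{th2} to $G^{(t)}$, and letting first $t\to\infty$ and then $\e\to0$.

We use two standard probabilistic results.

\begin{lemma}[The Chernoff bound, see \cite{JLR}]\label{chernoff}
Let $X$ be a sum of independent Bernoulli random variables, and let $0<\delta<1$ and $\lambda>0$.
\begin{enumerate}
\item If $\E(X)\ge\lambda$, then $\P[X\le(1-\delta)\lambda]\le e^{-\delta^2\lambda/2}$.
\item If $\E(X)\le\lambda$, then $\P[X\ge(1+\delta)\lambda]\le e^{-\delta^2\lambda/3}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[The local lemma, see \cite{AS}]\label{lll}
Consider finitely many events, each of probability at most $p$ and each mutually independent of all but at most $d\ge1$ of the others. If $4pd\le1$, then with positive probability none of them occurs.
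\end{lemma}

To apply the local lemma, we need random sets whose dependencies have short range.

\begin{definition}
A random set $S\subseteq E(G)$ is \textbf{\boldmath$r$-local} if there are independent random variables $\xi_v$, $v\in V(G)$, such that for each edge $e$, the event $e\in S$ is determined by those $\xi_v$ with $v$ at distance at most $r$ from $e$.
\end{definition}

\section{Strong edge-colorings of bipartite graphs}

The following lemma turns local random thin sets into a strong edge-coloring at almost no cost. It does not require $G$ to be bipartite, and we use it for both theorems.

\begin{lemma}\label{round}
For every $0<\e<1$ there is $\D_1=\D_1(\e)$ with the following property. Let $\D\ge\D_1$, let $G$ have maximum degree at most $\D$, and let $1\le\mu\le3$. Let $S_1,\dots,S_m$ be random subsets of $E(G)$, where $m\le\D^2$, and let $k_1,\dots,k_m\ge\D$ be integers. Suppose that
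\begin{enumerate}
\item each $S_i$ is almost surely $k_i$-thin,
\item each $S_i$ is $(2\log\D)$-local, and
\item $\sum_{i=1}^m\P[e\in S_i]\ge\mu$ for every edge $e$.
\end{enumerate}
Then $\sci(G)\le(1+\e)(k_1+\dots+k_m)/\mu$.
\end{lemma}

\begin{proof}
We take $\D$ large in terms of $\e$, and put
$$\delta=\e/4,\qquad M=\lceil\sqrt\D\,\rceil,\qquad C=(1-\delta)\mu M.$$
Take $M$ copies of each $S_i$, all $mM$ copies being independent. Call them $R_1,\dots,R_{mM}$, and let $\ell_j=k_i$ if $R_j$ is a copy of $S_i$. For an edge $e$, let $J(e)=\{j:e\in R_j\}$ be the set of indices available to $e$.

\begin{claim}\label{collect}
With positive probability, $|J(e)|\ge C$ for every edge $e$.
\end{claim}

\begin{proof}
The variable $|J(e)|$ is a sum of independent Bernoulli variables, and its mean is at least $\mu M\ge\sqrt\D$. By Lemma~\ref{chernoff},
$$\P[|J(e)|<C]\le e^{-\delta^2\sqrt\D/2}.$$
Put $r=2\log\D$. The event $|J(e)|<C$ is determined by the variables, from all the copies, at vertices within distance $r$ of $e$. It is therefore mutually independent of the corresponding events for all edges with no endpoint within distance $2r$ of $e$. There are at most $2\D^{2r+2}=e^{O(\log^2\D)}$ other edges, so Lemma~\ref{lll} applies.
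\end{proof}

Fix an outcome as in Claim~\ref{collect} in which every $R_j$ is $\ell_j$-thin, and fix for each $R_j$ an order that shows this. Now let every edge $e$ choose an index from $J(e)$, uniformly and independently. Let $E_j\subseteq R_j$ be the set of edges that choose $j$. The sets $E_j$ partition $E(G)$.

\begin{claim}\label{split}
With positive probability, every $E_j$ is $\lceil(1+\delta)\ell_j/C\rceil$-thin.
\end{claim}

\begin{proof}
For $e\in R_j$, let $Y_{e,j}$ count the edges of $E_j$ that conflict with $e$ and precede it in the order of $R_j$. This is a sum of fewer than $\ell_j$ independent Bernoulli variables, each of mean at most $1/C$. Since $\ell_j\ge\D$ and $C\le6\sqrt\D$, we have $\ell_j/C\ge\sqrt\D/6$. By Lemma~\ref{chernoff},
$$\P\left[Y_{e,j}\ge(1+\delta)\ell_j/C\right]\le e^{-\delta^2\sqrt\D/18}.$$
The variable $Y_{e,j}$ is determined by the choices of the edges that conflict with $e$. Each edge conflicts with fewer than $2\D^2$ others, so $Y_{e,j}$ shares a choice with at most $4\D^4mM\le\D^7$ of the variables $Y_{e',j'}$. By Lemma~\ref{lll}, with positive probability $Y_{e,j}<(1+\delta)\ell_j/C$ for all $j$ and all $e\in R_j$. The order that $E_j$ inherits from $R_j$ then proves the claim.
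\end{proof}

Fix an outcome as in Claim~\ref{split}, and color the sets $E_j$ from disjoint palettes using Observation~\ref{greedy}. Since $\delta\ell_j/C\ge1$, the number of colors is at most
$$\sum_{j=1}^{mM}\frac{(1+2\delta)\ell_j}{C}=\frac{1+2\delta}{1-\delta}\cdot\frac{k_1+\dots+k_m}{\mu}\le(1+\e)\frac{k_1+\dots+k_m}{\mu}.\qedhere$$
\end{proof}

In a bipartite graph, a single random order of one side gives the thin set that we need.

\begin{proof}[Proof of Theorem~\ref{th1}]
We may assume that $\e<1$ and, by symmetry, that $\D_A\ge\D_B$. Then $\D:=\D_A\ge\sqrt{D_0}$ is large, and $G$ has maximum degree at most $\D$.

Give the vertices $a\in A$ independent uniform labels $\xi_a\in[0,1]$. These are almost surely distinct. Each non-isolated vertex $b\in B$ selects the edge to its neighbor with the smallest label. Let $S$ be the set of selected edges. Then $S$ is $1$-local, and for every edge $ab$ with $a\in A$ and $b\in B$,
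$$\P[ab\in S]=\frac1{|N(b)|}\ge\frac1{\D_B}.$$

We show that $S$ is $\D_A$-thin. Order its edges by increasing label of the endpoint in $A$, breaking ties arbitrarily. Suppose that $a'b'\in S$ precedes $ab\in S$ and conflicts with it, where $a,a'\in A$. Then $b'\ne b$, since each vertex of $B$ selects at most one edge. As $G$ is bipartite, the conflict means that $ab'\in E(G)$ or $a'b\in E(G)$. In the second case, the rule by which $b$ selected $a$ gives $\xi_a\le\xi_{a'}$, while the order gives $\xi_{a'}\le\xi_a$. Hence $a'=a$, and again $ab'\in E(G)$. So in both cases $b'\in N(a)\setminus\{b\}$. Since $b'$ determines the edge $a'b'$, there are at most $\D_A-1$ such edges.

Apply Lemma~\ref{round} with $m=\D_B$, $\mu=1$, and $S_i=S$, $k_i=\D_A$ for all $i$. It gives $\sci(G)\le(1+\e)\D_A\D_B$.
\end{proof}

\section{Strong edge-colorings of general graphs}

We now describe the random thin sets for Theorem~\ref{th2}. The three properties that we need are stated as claims here and proved in Section~5.

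\begin{proof}[Proof of Theorem~\ref{th2}]
We may assume that $\e<1$ and that $\D$ is an integer, large in terms of $\e$. Put $h=15/\e$. Give every vertex $v$ a \emph{time} $t_v$, exponentially distributed with mean $\D$, and a \emph{label} $\zeta_v$, uniform in $[0,1]$. All these variables are independent, and we disregard the null event that two of them coincide.

Go through the vertices $v$ with $t_v\le h$ in increasing order of time, and declare $v$ a \emph{center} if none of its neighbors is already a center. For $0\le t\le h$, define
$$W_t=V(G)\setminus\bigcup\{N[u]:u\text{ is a center and }t_u<t\},\qquad d_t(v)=|N(v)\cap W_t|.$$
Thus $v$ is a center if and only if $t_v\le h$ and $v\in W_{t_v}$.

Let $a$ be a center and write $t=t_a$. For each $b\in N(a)\cap W_t$, we \emph{select} the edge $ab$, with center $a$ and \emph{leaf} $b$. The vertex $b$ leaves $W_t$ immediately after time $t$. So every vertex is the leaf of at most one selected edge, and no edge is selected twice. If $b$ has the $i$-th smallest label in $N(a)\cap W_t$, we call $i$ the \emph{rank} of $ab$, and we define the \emph{slack} of $ab$ to be
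$$d_t(a)+d_t(b)-i.$$
The slack is positive, because $i\le d_t(a)$ and $d_t(b)\ge1$. For $z\in\{0,1,\dots,\D\}$, let $S_z$ be the set of selected edges with slack at least $z$. In particular, $S_0$ consists of all selected edges.

\begin{claim}\label{thin}
For every $z\in\{0,1,\dots,\D\}$, the set $S_z$ is $(2\D-z)$-thin.
\end{claim}

A large $z$ saves colors, but it discards the edges whose endpoints have lost many neighbors. Such edges compensate by staying inside $W_t$ for longer, and we balance the two effects by mixing values of $z$. Let $Z_0$ be the list of length $3\D$ that contains each of $0,1,\dots,\D-1$ twice and contains the value $\D$ exactly $\D$ times. Let $Z$ be obtained from $Z_0$ by appending $\lceil\e\D/10\rceil$ further zeros. Sums over these lists are taken with multiplicity.

\begin{claim}\label{cover}
Every edge $e$ satisfies $\sum_{z\in Z}\P[e\in S_z]\ge3$.
\end{claim}

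The sets $S_z$ need not be local, but they become local after we discard a very small proportion of the edges.

\begin{claim}\label{local}
For every $z\in\{0,1,\dots,\D\}$, there is a $(2\log\D)$-local random set $S'_z\subseteq S_z$ such that $\P[e\in S_z\setminus S'_z]\le\D^{-3}$ for every edge $e$.
\end{claim}

By Claim~\ref{thin} and Observation~\ref{greedy}, the set $S'_z$ is $(2\D-z)$-thin, and $2\D-z\ge\D$. The list $Z$ has at most $\D^2$ entries, so Claims~\ref{cover} and~\ref{local} give
$$\sum_{z\in Z}\P[e\in S'_z]\ge3-\frac1\D$$
for every edge $e$. The entries of $Z_0$ sum to $\D(\D-1)+\D^2$, and hence
$$\sum_{z\in Z}(2\D-z)=4\D^2+\D+2\D\left\lceil\frac{\e\D}{10}\right\rceil\le\left(4+\frac\e5\right)\D^2+3\D.$$
Apply Lemma~\ref{round} to the sets $S'_z$, $z\in Z$, with $\mu=3-1/\D$ and with $\e/10$ in place of $\e$. For large $\D$, we obtain
$$\sci(G)\le\left(1+\frac\e{10}\right)\frac{(4+\e/5)\D^2+3\D}{3-1/\D}\le\left(\frac43+\e\right)\D^2.$$
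It remains only to verify the three claims.
\end{proof}

\section{Proofs of the remaining claims}

We keep the notation of Section~4.

\begin{proof}[Proof of Claim~\ref{thin}]
Order the selected edges by the times of their centers, and order edges with the same center by rank. Let $ab\in S_z$ have center $a$ and rank $i$, and write $t=t_a$. Exactly $i-1$ earlier selected edges have center $a$.

Consider an earlier selected edge $a'b'$ that conflicts with $ab$ and has center $a'\ne a$. Then $t_{a'}<t$. Since $a,b\in W_t$, neither $a$ nor $b$ lies in $N[a']$. So the two edges are disjoint, and $a'$ has no neighbor in $\{a,b\}$. The conflict therefore forces $b'\in N(a)\cup N(b)$. Moreover, $b'\notin W_t$, because $b'\in N(a')$. Each vertex is the leaf of at most one selected edge, so the number of such edges $a'b'$ is at most
$$|N(a)\setminus W_t|+|N(b)\setminus W_t|\le2\D-d_t(a)-d_t(b).$$
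In total, $ab$ conflicts with at most $2\D-(d_t(a)+d_t(b)-i)-1\le2\D-z-1$ earlier selected edges.
\end{proof}

For Claim~\ref{cover}, we compare the rate at which an edge is selected with the rate at which one of its endpoints leaves $W_t$. The next lemma computes both rates.

\begin{lemma}\label{rate}
For every vertex $v$ and every real function $g$ on the subsets of $V(G)$,
$$\E\big(\one[v\text{ is a center}]\,g(W_{t_v})\big)=\frac1\D\int_0^h\E\big(\one[v\in W_t]\,g(W_t)\big)\,dt,$$
where the variable on the left is zero when $v$ is not a center.
\end{lemma}

\begin{proof}
Let $W'_t$ be defined as $W_t$, but with $t_v$ replaced by $\infty$. This process is independent of $t_v$. Put $f(t)=\E(\one[v\in W'_t]\,g(W'_t))$, and let $0\le t\le h$.

If $t\le t_v$, then $W_t=W'_t$. If $t>t_v$, then $v\notin W_t$, since either $v$ is a center or it has a center as a neighbor before time $t_v$. Therefore
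$$\E\big(\one[v\in W_t]\,g(W_t)\big)=\P[t_v\ge t]\,f(t)=e^{-t/\D}f(t).$$
On the other hand, $v$ is a center if and only if $t_v\le h$ and $v\in W'_{t_v}$. Conditioning on $t_v$ shows that the left side of the lemma equals $\int_0^h\D^{-1}e^{-t/\D}f(t)\,dt$, as required.
\end{proof}

For an integer $s\ge0$, let $n(s)$ be the number of entries of $Z_0$ that are at most $s$. Thus $n(s)=2(s+1)$ for $s<\D$, and $n(s)=3\D$ for $s\ge\D$. For integers $1\le x,y\le\D$, define
$$\Psi(x,y)=\frac1x\sum_{s=y}^{x+y-1}n(s).$$
The list $Z_0$ was chosen to make the following inequality hold.

\begin{lemma}\label{psi}
For all integers $1\le x,y\le\D$, we have $\Psi(x,y)+\Psi(y,x)\ge3(x+y)$.
\end{lemma}

\begin{proof}
Suppose first that $x+y\le3\D/2$. Then $n(s)\ge2(s+1)$ for all $s\le x+y-1$, and so $\Psi(x,y)\ge x+2y+1$. Adding the same bound for $\Psi(y,x)$ gives the result.

Suppose next that $x+y>3\D/2$. In the sum defining $\Psi(x,y)$, exactly $\D-y$ terms have $s<\D$, and all other terms equal $3\D$. For each term with $s<\D$, we have
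$$3\D-n(s)\le3\D-2y\le2x.$$
Hence $\Psi(x,y)\ge3\D-2(\D-y)\ge3y$. By symmetry, $\Psi(y,x)\ge3x$, and the result follows.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cover}]
Write $e=ab$. Let $I_t$ be the indicator of the event that $a,b\in W_t$, and put $q=\E(I_h)$.

The indicator $I_t$ starts at $1$. It drops to $0$ exactly when some $v\in N[a]\cup N[b]=N(a)\cup N(b)$ becomes a center at a time $t_v$ with $I_{t_v}=1$, and this happens for at most one $v$. Summing Lemma~\ref{rate} over these vertices $v$ gives
\begin{equation}\label{death}
\begin{split}
1-q&=\frac1\D\int_0^h\E\big(I_t\,|(N(a)\cup N(b))\cap W_t|\big)\,dt\\
&\le\frac1\D\int_0^h\E\big(I_t\,(d_t(a)+d_t(b))\big)\,dt.
\end{split}
\end{equation}

Now condition on all the times, and suppose that $e$ is selected with center $a$. Put $x=d_{t_a}(a)$ and $y=d_{t_a}(b)$. The labels are independent of the times, so the rank of $e$ is uniform on $\{1,\dots,x\}$, and its slack is uniform on $\{y,\dots,x+y-1\}$. The conditional expectation of the number of entries $z$ of $Z_0$ with $e\in S_z$ is therefore $\Psi(x,y)$. If $e$ is selected with center $b$, the same holds with $a$ and $b$ exchanged. Applying Lemma~\ref{rate} with $v=a$ and with $v=b$, we obtain
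$$\sum_{z\in Z_0}\P[e\in S_z]=\frac1\D\int_0^h\E\Big(I_t\,\big(\Psi(d_t(a),d_t(b))+\Psi(d_t(b),d_t(a))\big)\Big)\,dt,$$
where the variable inside the expectation is zero when $I_t=0$. By Lemma~\ref{psi} and \eqref{death},
\begin{equation}\label{main}
\sum_{z\in Z_0}\P[e\in S_z]\ge3(1-q).
\end{equation}

Finally, Lemma~\ref{rate} and the fact that $I_t$ is nonincreasing give
$$\P[e\in S_0]=\frac2\D\int_0^h\E(I_t)\,dt\ge\frac{2hq}\D.$$
So the zeros appended to $Z_0$ contribute at least $\frac{\e\D}{10}\cdot\frac{2hq}{\D}=3q$ to the sum over $Z$. Together with \eqref{main}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Claim~\ref{local}]
Call a path $v_0v_1\dots v_i$ \emph{descending} if $h\ge t_{v_0}>t_{v_1}>\dots>t_{v_i}$. Its length is $i$, which may be zero. Put $r=\lceil\log\D\rceil$. Call an edge $e$ \emph{safe} if no descending path of length $r$ starts within distance two of $e$, and let $S'_z$ be the set of safe edges of $S_z$.

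At most $6\D^2$ vertices lie within distance two of $e$, and each starts at most $\D^r$ paths of length $r$. A given such path is descending with probability at most $(h/\D)^{r+1}/(r+1)!$. Since $h$ does not depend on $\D$, for large $\D$ we have
$$\P[e\text{ is not safe}]\le\frac{6\D h^{r+1}}{(r+1)!}\le6\D\left(\frac{3h}{r+1}\right)^{r+1}\le\D^{-3}.$$

To prove locality, we first show the following by induction on $i$. If no descending path of length $i$ starts at $v$, then changing times at vertices at distance more than $i$ from $v$ does not affect whether $v$ is a center. This is clear when $t_v>h$, which covers the case $i=0$. Otherwise, $v$ is a center if and only if no neighbor $u$ with $t_u<t_v$ is a center. The set of these neighbors is unchanged, and none of them starts a descending path of length $i-1$. The induction hypothesis applies to each of them.

Now let $e=ab$, and consider two outcomes whose times and labels agree within distance $r+2$ of $e$. Then $e$ is safe in both outcomes or in neither. If it is safe, the previous paragraph shows that the two outcomes have the same centers within distance two of $e$. They therefore give the same sets $W_t\cap(N(a)\cup N(b))$ for all $t$. It follows that $e$ is selected in both outcomes or in neither, and that it has the same slack in both if selected. Thus $S'_z$ is $(r+2)$-local with respect to the variables $\xi_v=(t_v,\zeta_v)$, and $r+2\le2\log\D$.
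\end{proof}

All three claims are now established, and with them Theorem~\ref{th2}.

\section{Concluding remarks}

Theorem~\ref{th1} and Corollary~\ref{frac} settle the asymptotic and fractional forms of the two bipartite conjectures. We do not prove the exact inequality $\sci(G)\le\D_A\D_B$. Our whole loss occurs in Lemma~\ref{round}, where the numbers $|J(e)|$ and $Y_{e,j}$ fluctuate around their means. An exact proof along these lines would need a rounding step with no loss.

For general graphs, a gap remains between $4/3$ and the conjectured $5/4$. The blow-up of the five-cycle shows where our argument is wasteful. In this graph, at most $3\D/2$ edges are selected in one run of the process, yet we charge $2\D-z$ colors for the set $S_z$. The excess charged for the entries $z<\D/2$ of $Z_0$ accounts, to leading order, for the difference $\D^2/12$. These entries are needed for edges whose endpoints have lost most of their neighbors. For such an edge, the greedy bound treats all earlier conflicting edges as if they had distinct colors, although their leaves come from several different centers. It would be interesting to show that many of their colors can be made to coincide.

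Finally, Lemma~\ref{round} divides the colors into disjoint palettes, so it does not apply directly to list coloring. We ask whether Theorems~\ref{th1} and~\ref{th2} also hold for the list version of the strong chromatic index.

\end{document}
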